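# Global Birkhoff coordinates for the KP-II equation on the two-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global real analytic Birkhoff coordinates for the periodic KP-II equation on $L^2$ and on every Sobolev space $H^s$, $s\ge0$, with no smallness assumption. It follows that every solution is almost periodic in time, that all Sobolev norms stay bounded, and that cnoidal waves are nonlinearly stable under doubly periodic perturbations. The main tool is a global version of the infinite-dimensional Vey theorem.

## 1. Introduction

Fix $Y>0$ and consider the KP-II equation
$$u_t=-u_{xxx}+6uu_x-3\partial_x^{-1}u_{yy},\qquad (x,y)\in\mathbb R/2\pi\mathbb Z\times\mathbb R/Y\mathbb Z. \tag{1}$$

**Notation.** Put $\gamma=2\pi/Y$ and $\Lambda=\mathbb Z\times\gamma\mathbb Z$. We write $l=(m,n)\in\Lambda$ and $e_l=e^{i(mx+ny)}$. The letter $k=(M,N)$ always denotes a point of $\Lambda_+=\{M\ge1\}$. Let $\langle f\rangle$ be the mean of $f$, and set
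$$\|f\|_s=\|(1+|l|)^s\hat f\|_{\ell^2},\qquad \|f\|_{\mathcal A}=\|\hat f\|_{\ell^1}.$$
The space $H^s$ consists of the real functions with $\|f\|_s<\infty$ and $\hat f(0,n)=0$ for all $n$. Its complexification is $H^s_{\mathbb C}$.

The symplectic form is $\omega(f,g)=\langle g\,\partial_x^{-1}f\rangle$. We write $dF(v)=\langle v\nabla F\rangle$, $X_F=\partial_x\nabla F$ and $\{F,G\}=dF(X_G)$. Equation (1) has the Hamiltonian
$$\mathcal H(u)=\big\langle \tfrac12u_x^2-\tfrac32(\partial_x^{-1}u_y)^2+u^3\big\rangle .$$

### Previous results

Global Birkhoff coordinates are known for KdV [KaP], defocusing NLS [GrK] and Benjamin–Ono [GeK], all in one space dimension. For KP their construction is stated as an open problem in [GP], and the recent perturbation theory [LYY] has to work without them. To my knowledge, the best results on the long-time dynamics of (1) are the following.

* Bourgain [B] proved that (1) defines a jointly continuous global flow on $H^s$ for every $s\ge0$. See [HST] for arbitrary periods and for local results below $L^2$.
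* Krichever [Kr] and Feldman, Knörrer and Trubowitz [FKT] developed the associated spectral theory. It gives finite-gap approximation, and almost periodicity in time for real analytic data.
* For data of finite smoothness, the known bounds on Sobolev norms grow in time (Tzvetkov [T]). The Hamiltonian is not coercive.
* Haragus, Li and Pelinovsky [HLP] proved linear stability of cnoidal waves under doubly periodic perturbations. They state nonlinear stability as an open problem.

### New results

**Theorem 1.** There is a bijection $\Phi:H^0\to H^0$ with the following properties.

(a) For every $s\ge0$, $\Phi$ is a real analytic diffeomorphism of $H^s$ onto itself, with $\Phi(0)=0$ and $d\Phi(0)=\mathrm{id}$.

(b) $\Phi$ preserves $\omega$ and $\|\cdot\|_0$, and it commutes with translations. In particular, the functions $z_k(u)=M^{-1/2}\widehat{\Phi(u)}(k)$ are global canonical coordinates: $\omega=-i\sum_k dz_k\wedge d\bar z_k$.

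(c) On $H^1$, the Hamiltonian $\mathcal H$ depends only on the actions $I_k=|z_k|^2$.

**Theorem 2.** Let $s\ge0$, and let $u(t)$ solve (1) with $u(0)=u_0\in H^s$.

(a) We have $z_k(u(t))=e^{i\nu_kt}z_k(u_0)$, where $\nu_k\in\mathbb R$ depends only on the actions. The map $u:\mathbb R\to H^s$ is almost periodic.

(b) If $\sigma>0$ and $\|u_0\|_\sigma\le R$, then $\sup_t\|u(t)\|_s\le C(s,\sigma,R)(1+\|u_0\|_s)$.

(c) For each $u_*\in H^s$, the torus $\mathcal T=\{u: I_k(u)=I_k(u_*)\ \forall k\}$ is compact in $H^s$ and stable. Precisely, if $u_0$ is close enough to $\mathcal T$, then
$$\sup_t\operatorname{dist}_{H^s}(u(t),\mathcal T)\le C\operatorname{dist}_{H^s}(u_0,\mathcal T).$$

(d) If $u_*(x)$ is a cnoidal wave of KdV with zero mean and period $2\pi$, not necessarily minimal, then $\mathcal T$ is the circle of its translates.

By scaling and Galilean invariance, (c) and (d) give orbital stability of every cnoidal wave under perturbations that are subharmonic in $x$ and have any fixed period in $y$.

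### Method

We follow the strategy of Bambusi and Maspero [BM] for the Toda lattice, which builds on Kuksin and Perelman [KuP] and Eliasson [E]. One reduces the Lax operator to $2\times2$ blocks and estimates them uniformly by majorants. A Vey theorem, proved by torus averaging and a Moser homotopy, then produces the coordinates. No angles have to be constructed.

Those theorems are local. Section 2 proves a global one; its emphasis on the torus action follows Zung [Z]. Sections 3–5 verify its hypotheses for the non-selfadjoint operator $\partial_y-\partial_x^2+u$.

## 2. A global Vey theorem

A family of maps is **tame** on an open set $U\subset H^0_{\mathbb C}$ if its members are holomorphic from $U$ to $H^0_{\mathbb C}$ and satisfy, with common constants,
$$\|F(u)\|_s\le C_s(1+\|u\|_s)\qquad(s\ge0,\ u\in U\cap H^s_{\mathbb C}).$$
It is tame on a set of real points if it is tame on a complex neighbourhood of each of them. We use four elementary facts.

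* Tame maps are holomorphic in each $H^s_{\mathbb C}$, since they are locally bounded and have holomorphic Fourier coefficients.
* Compositions and averages of tame maps are tame.
* Over a bounded time interval, the flows of a tame family of vector fields are tame near any point whose trajectories stay in a compact subset of $H^0$. Indeed, the bounds are uniform near that set. Gronwall's inequality in $H^0$ keeps nearby complex trajectories there, and Gronwall's inequality in $H^s$ gives the estimate.
* If $X_F,X_G$ are tame and $\{F,G\}=0$, the two fields commute. To see this, differentiate $\omega(X_F,X_G)=0$ and use the symmetry of Hessians.

Put $I_k^0(u)=|\hat u(k)|^2/M$. Its Hamiltonian flow multiplies $\hat u(k)$ by $e^{it}$.

**Theorem 3.** Let $I_k:H^0\to\mathbb R$ be real analytic, and put $X_k=X_{I_k}$. Assume:

* **(V1)** $I_k=I_k^0+O(\|u\|_0^3)$, and $I_k$ is translation invariant and weakly sequentially continuous.
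* **(V2)** Each real point has a complex neighbourhood on which all $I_k$ are holomorphic, $\sum M|I_k|$ is bounded, and the finite sums $\sum\theta_kX_k$ with $|\theta_k|\le1$ form a tame family.
* **(V3)** $\{I_k,I_{k'}\}=0$ for all $k,k'$.
* **(V4)** The time-$2\pi$ map of each $X_k$ is the identity near $0$.

Then there is a bijection $\Phi$ satisfying Theorem 1(a),(b), with $\Phi$ and $\Phi^{-1}$ tame, such that $I_k=I_k^0\circ\Phi$.

*Proof.* **Step 1: the fields $X_\theta$.** For fixed $u$, the series $X_\theta(u)=\sum\theta_kX_k(u)$ converges in $H^0_{\mathbb C}$, uniformly for $|\theta_k|\le1$. Otherwise there would be infinitely many disjoint blocks of norm at least $\varepsilon$. Some signed sum of $J$ of them would have norm at least $\varepsilon\sqrt J$, contradicting (V2).

Hence the fields $X_\theta$, for uniformly bounded real $\theta$, form a tame family. They are jointly continuous in $(\theta,u)$ for the product topology in $\theta$. They commute, and they preserve $\omega$ and every $I_k$. They also preserve $\|u\|_0$, because translation invariance gives $\langle uX_k(u)\rangle=0$.

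**Step 2: an invariant Liouville field.** Let $D$ be a ball about $0$, or all of $H^0$, and suppose the fields $X_\theta$ are complete on $D$. This holds for a small ball, since the norm is conserved.

By (V4) and analyticity, each $X_k$ has a $2\pi$-periodic flow on $D$. The time-one maps $T^\theta$ of $X_\theta$ therefore define a continuous action of the compact group $\mathbb G=(\mathbb R/2\pi\mathbb Z)^{\Lambda_+}$. The orbits are compact, so the $T^\theta$ form a tame family. Average the Euler field with respect to Haar measure:
$$Z(u)=\int_{\mathbb G}\frac{d}{dr}\Big|_{r=1}T^{-\theta}(rT^\theta u)\,d\theta .$$
By Cauchy's formula in $r$, $Z$ is tame. It commutes with $\mathbb G$ and with translations. Each integrand is a pullback of the Euler field by a map preserving $\omega$, the norm and the origin. Hence
$$\mathcal L_Z\omega=2\omega,\qquad \langle uZ(u)\rangle=\|u\|_0^2,\qquad Z(u)=u+O(\|u\|_0^2). \tag{2}$$
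Let $F^t$ denote the flow of $Z$.

**Step 3: the map near the origin.** For $0\le r\le1$, consider
$$\frac{dv}{dr}=V_r(v):=\frac{Z(rv)-rv}{r^2}. \tag{3}$$
If $r<\varrho$ and $\varrho\|v\|_0$ is small, then
$$V_r(v)=\frac1{2\pi i}\oint_{|\zeta|=\varrho}\frac{Z(\zeta v)}{\zeta^2(\zeta-r)}\,d\zeta .$$
So on any complex ball about $0$, the fields $V_r$ with $0\le r\le r_0$ are tame for some $r_0>0$. For a small ball we can take $r_0=1$. By (2), the flow of (3) preserves $\omega$ and the norm.

The solution with $v(1)=u$ is $v(r)=r^{-1}F^{\log r}(u)$. For small $u$, define
$$\Phi(u)=v(0)=\lim_{r\to0}r^{-1}F^{\log r}(u).$$
This map is symplectic, norm preserving, tangent to the identity and translation equivariant. The limit formula also gives
$$\Phi\circ T^\theta=dT^\theta(0)\circ\Phi,\qquad \Phi\circ F^t=e^t\Phi .$$
By the first identity and (V1), $\Phi$ sends $X_k$ to $X_{I_k^0}$. Since $\Phi$ is symplectic, $I_k=I_k^0\circ\Phi$. Therefore, near $0$,
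$$\|u\|_0^2=2\sum_kMI_k(u),\qquad dI_k(Z)=2I_k. \tag{4}$$

**Step 4: globalization.** By (V2), both sides of the first identity in (4) are analytic on $H^0$. So that identity holds everywhere.

For $u\in H^0$ and $c_0>0$, consider the set
$$\{v:\ \text{for some }c\in[0,c_0],\ I_k(v)=cI_k(u)\text{ for all }k\}.$$
It is compact. Indeed, it is bounded by (4) and weakly sequentially closed by (V1). Along a weakly convergent sequence for which $c$ converges, (4) gives convergence of the norms, and hence strong convergence.

It follows that the $X_\theta$ are complete on $H^0$, so Step 2 defines $Z$ globally. The second identity in (4) extends by analyticity, and gives $I_k\circ F^t=e^{2t}I_k$. By the same compactness, $Z$ is complete.

Thus solutions of (3) extend over $(0,1]$. They also exist near $r=0$, in both directions, by Step 3 and conservation of the norm. So $\Phi:v(1)\mapsto v(0)$ is a bijection of $H^0$, and $\Phi^{\pm1}$ are tame. The identities of Step 3 extend by analyticity. ∎

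## 3. The actions

### 3.1 Floquet exponents

Let $W$ be the space with norm $\|(1+m^2+|n|)\hat\varphi\|_{\ell^2}$. It embeds in $\mathcal A$. For $b\in\mathbb C$ and $u\in H^0_{\mathbb C}$, consider
$$A(b,u)=-\partial_y+(\partial_x+b)^2-u$$
on $L^2$, with domain $W$. Then $A\varphi=\lambda\varphi$ exactly when $\psi=e^{bx+\lambda y}\varphi$ solves $\psi_y=\psi_{xx}-u\psi$.

We have $\lambda-A=P+u$, where $P$ has symbol $P(l)=\lambda+in-(b+im)^2$. With $a=\operatorname{Im}b$ and $E=\operatorname{Re}\lambda-(\operatorname{Re}b)^2$,
$$\operatorname{Re}P=E+(m+a)^2,\qquad \operatorname{Im}P=\operatorname{Im}\lambda+n-2(m+a)\operatorname{Re}b .$$
Clearly $\|P^{-1}\|_{L^2\to\mathcal A}\le\|1/P\|_{\ell^2}$, so $\|uP^{-1}\|\le\|u\|_0\|1/P\|_{\ell^2}$. If $|\operatorname{Re}P|\ge1$ on $\Lambda$, summation in $n$ gives
$$\|1/P\|_{\ell^2}^2\lesssim\sum_m|E+(m+a)^2|^{-1}.$$
This tends to $0$ as $E\to+\infty$. It also tends to $0$ as $E\to-\infty$ with $\sqrt{-E}$ at distance at least $1/4$ from every $|m+a|$.

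Hence $A$ is a holomorphic family with compact resolvent, and its spectrum lies in a left half-plane. Conjugation by $e_l$ shows that the spectrum is invariant under $\lambda\mapsto\lambda+i\gamma$ and under $b\mapsto b+i$.

We list the eigenvalues modulo $i\gamma$, with algebraic multiplicity, as $\lambda_1,\lambda_2,\dots$, so that $r_j=\operatorname{Re}\lambda_j$ is nonincreasing. Put $\mu_j=e^{Y\lambda_j}$. At $u=0$ the list consists of the numbers $(b+im)^2$, $m\in\mathbb Z$. Deforming $u$ to $0$, and using the eigenvalue-free vertical lines just found, shows that the list is always infinite.

The eigenvalues depend continuously on $(b,u)$, **even when $u$ converges only weakly**. Indeed, for large $\operatorname{Re}\lambda$,
$$(P+u)^{-1}=P^{-1/2}(1+P^{-1/2}uP^{-1/2})^{-1}P^{-1/2}.$$
Moreover $\|P^{-1/2}vP^{-1/2}\|_{HS}^2=\sum_hc(h)|\hat v(h)|^2$, where $c(h)=\sum_l|P(l)P(l+h)|^{-1}\to0$ as $h\to\infty$. So weak convergence implies norm resolvent convergence.

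**Lemma 4.** Let $K\subset H^0$ be compact, and let $\varepsilon,C>0$. If $|\operatorname{Re}b|$ is large and $u\in K$, then every eigenvalue with $E\ge-C$ lies within $\varepsilon$ of the spectrum of $A(b,0)$.

*Proof.* Suppose $|P|\ge\varepsilon$ on $\Lambda$ and $E\ge-C$. Then $\|1/P\|_{\ell^2}\le C'$. For $h=(m',n')$ with $m'\ne0$, we have $|P(l+h)-P(l)|\ge|n'-2m'\operatorname{Re}b|$. Hence
$$\|P^{-1}e_hP^{-1}\|_{L^2\to\mathcal A}\le \frac{2C'}{|n'-2m'\operatorname{Re}b|}\longrightarrow0 .$$
Also $\|P^{-1}vP^{-1}\|_{L^2\to\mathcal A}\le C'^2\|v\|_0$. Approximation by trigonometric polynomials gives $\|(uP^{-1})^2\|\to0$, uniformly on $K$. So $P+u$ is invertible. ∎

Since $r_j(b,0)-r_{j+2}(b,0)\ge1$, unperturbed eigenvalues cluster at most in pairs. Applying the lemma along $\tau u$, $0\le\tau\le1$, we conclude that the first $j$ eigenvalues move by $o(1)$ as $|\operatorname{Re}b|\to\infty$. In particular,
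$$r_j(b,u)-r_j(b,0)\to0,\quad\text{uniformly in }\operatorname{Im}b\text{ and in }u\in K. \tag{5}$$

### 3.2 Separation of the exponents

The next statement is an analogue of the Harnack property of dimer spectral curves [KOS]. At $u=0$ it is immediate.

**Proposition 5.** For real $u\in H^0$, we have $r_j(b,u)>r_{j+1}(b,u)$ whenever $\operatorname{Im}b\notin j/2+\mathbb Z$.

We use Sturm's theorem in the following form [A]. Let $f\not\equiv0$ be a real solution of $f_y=f_{xx}+pf_x+qf$ on a circle, with smooth bounded coefficients. Then the number of zeros of $f(\cdot,y)$ is finite and nonincreasing in $y$. It drops strictly across any $y$ at which there is a multiple zero.

*Proof.* **Step 1.** Let $u$ be smooth, and let $a=\operatorname{Im}b$ be rational with $2a\notin\mathbb Z$. We claim that the $r_j$ are distinct. Suppose two of them equal $r$. There are two cases.

* There are independent eigenfunctions $\varphi_1,\varphi_2$ whose eigenvalues $\lambda^{(1)},\lambda^{(2)}$ have real part $r$ and are either equal or incongruent modulo $i\gamma$. Put $\chi_i=e^{iax+\lambda^{(i)}y}\varphi_i$.
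* There is a Jordan chain $(A-\lambda)\varphi_2=\varphi_1$. Put $\chi_1=e^{iax+\lambda y}\varphi_1$ and $\chi_2=e^{iax+\lambda y}(\varphi_2+y\varphi_1)$.

In both cases $\chi_1,\chi_2$ span a two-dimensional complex space $\mathcal E$ of smooth solutions of the real equation
$$\chi_y=(\partial_x+\operatorname{Re}b)^2\chi-u\chi .$$
They are periodic in $x$ because $a$ is rational. Since $\chi(x+2\pi,y)=e^{2\pi ia}\chi(x,y)$ and $e^{2\pi ia}$ is not real, the map $\chi\mapsto\operatorname{Re}\chi$ is injective on $\mathcal E$. Choose $\chi\ne0$ such that $\operatorname{Re}\chi$ has a multiple zero at $(0,0)$.

Choose integers $n_p\to\infty$ with $e^{in_pY\operatorname{Im}\lambda}\to1$ for the eigenvalues involved. Then there are nonzero real numbers $c_p^\pm$ such that both sequences $c_p^\pm\chi(x,y\pm n_pY)$ converge to the same $\chi_\infty\in\mathcal E\setminus\{0\}$. If $\chi$ has no term linear in $y$, take $c_p^\pm=e^{\mp rn_pY}$. Otherwise divide this by $\pm n_p$.

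Choose $y_0$ such that $\operatorname{Re}\chi_\infty(\cdot,y_0)$ has only simple zeros. For large $p$, the function $\operatorname{Re}\chi$ has equally many zeros at $y_0-n_pY$ and at $y_0+n_pY$. This contradicts the strict drop at $y=0$.

**Step 2.** Put $\sigma_j=r_1+\dots+r_j$ and $\sigma_0=0$. Where $r_J>r_{J+1}$, the numbers $\mu_1,\dots,\mu_J$ are the roots of a monic polynomial whose coefficients are holomorphic in $b$. This follows by taking traces against Riesz projections.

In particular, $\sigma_j$ is harmonic in $b$ where $r_j>r_{j+1}$. It is subharmonic everywhere. Indeed, locally $Y\sigma_j$ is the logarithm of the spectral radius of the $j$-th exterior power of a holomorphic companion matrix, and such functions are subharmonic [V].

Let $\Sigma$ be an open horizontal strip that avoids $\operatorname{Im}b\in j/2+\mathbb Z$. Suppose $u_p\to u$ and $r_j>r_{j+1}$ on $\Sigma$ for every $u_p$. Then $\sigma_j(\cdot,u)$ is harmonic on $\Sigma$, as a locally uniform limit of harmonic functions. So
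$$r_j-r_{j+1}=2\sigma_j-\sigma_{j-1}-\sigma_{j+1}$$
is nonnegative and superharmonic for the potential $u$. By (5) it is not identically zero. By the minimum principle it is positive on $\Sigma$.

**Step 3.** Let $u$ be smooth and let $\varepsilon\in(0,\frac12)$ be rational. Consider the set of $\tau\in[0,1]$ for which the potential $\tau u$ has $r_j>r_{j+1}$ on the closed strip
$$j/2+\varepsilon\le\operatorname{Im}b\le j/2+1-\varepsilon .$$
This set contains $0$. It is open by (5) and continuity. It is closed by Step 2 in the interior of the strip and Step 1 on its boundary. So it contains $1$.

Letting $\varepsilon\to0$ proves the proposition for smooth $u$. Step 2 extends it to all of $H^0$. ∎

### 3.3 Gaps and actions

Fix $M\ge1$ and write $b=\xi-iM/2$ with $|\operatorname{Im}\xi|<\frac12$. By Proposition 5, the pair $r_M,r_{M+1}$ is separated from all other $r_j$. So
$$\Delta_M(\xi,u)=\frac{\mu_M+\mu_{M+1}}{2\sqrt{\mu_M\mu_{M+1}}}$$
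is holomorphic in $\xi$ and continuous in $u\in H^0$. The continuous square root is fixed by $\Delta_M(\xi,0)=\cos(YM\xi)$. The function $\Delta_M$ has three properties.

* It is real for real $\xi$, by complex conjugation.
* It does not take values in $[-1,1]$ for nonreal $\xi$, by Proposition 5.
* By Lemma 4, $\Delta_M^2-\cos^2(YM\xi)\to0$ as $|\operatorname{Re}\xi|\to\infty$. This is uniform for $|\operatorname{Im}\xi|\le\frac14$ and $u$ in compact sets.

Let $u$ range over a compact convex set containing $0$. For all large $L$ with $\cos(YML)=0$, the function $\Delta_M^2-1$ has no zero on the boundary of the rectangle $|\operatorname{Re}\xi|\le L$, $|\operatorname{Im}\xi|\le\frac14$. Its zeros are all real. By the argument principle they can be labelled, in increasing order and continuously in $u$, as
$$\xi_N^-(u)\le\xi_N^+(u)\quad(N\in\gamma\mathbb Z),\qquad \xi_N^\pm(0)=N/(2M).$$
By continuity $\Delta_M(\xi_N^\pm)=(-1)^{N/\gamma}$. Hence the **gaps** $\Gamma_k=[\xi_N^-,\xi_N^+]$ are disjoint for fixed $M$. Also $|\Delta_M|\ge1$ on $\Gamma_k$. Otherwise $\Delta_M$ would have a real critical point with value in $(-1,1)$, and would take such values at nonreal points.

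In analogy with the formula of Flaschka and McLaughlin [FM], define
$$I_k(u)=\frac2{\pi Y}\int_{\Gamma_k}\operatorname{arccosh}|\Delta_M(\xi,u)|\,d\xi .$$

**Lemma 6.** $I_k$ is real analytic, translation invariant and weakly sequentially continuous on $H^0$.

*Proof.* Let $D\supset\Gamma_k$ be a convex open subset of the strip on which $(-1)^{N/\gamma}\Delta_M$ has positive real part. The function $q=\big(\operatorname{arccosh}((-1)^{N/\gamma}\Delta_M)\big)^2$ is holomorphic on $D$, and its only zeros are $\xi_N^\pm$. So $\sqrt q$ is single valued on $D\setminus\Gamma_k$. Choose the branch with $\operatorname{Re}\sqrt q>0$ for $\operatorname{Im}\xi>0$.

The two eigenvalues of the pair are $c(\xi)\pm\sqrt q/Y$, with $c$ holomorphic on $D$. They are simple off $\Gamma_k$. Put $\lambda^k=c-\sqrt q/Y$. Shrinking a positively oriented contour onto the gap gives
$$I_k(u)=\frac1\pi\oint\lambda^k(\xi,u)\,d\xi . \tag{6}$$
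The same contour serves for nearby real $u$, and simple eigenvalues extend holomorphically to complex $u$. This proves analyticity.

Translates of $u$ give conjugate operators, and the labels of the gaps are preserved by continuity. This proves translation invariance.

Let $u_p\rightharpoonup u$. By §3.1, $\Delta_M^2(\cdot,u+\tau(u_p-u))\to\Delta_M^2(\cdot,u)$, locally uniformly in $\xi$ and uniformly in $\tau\in[0,1]$. For large $p$, no zero crosses a given small contour around $\Gamma_k(u)$ as $\tau$ varies. Hence $\xi_N^\pm(u_p)\to\xi_N^\pm(u)$, and so $I_k(u_p)\to I_k(u)$. ∎

From now on put $\delta=\min(1,\gamma)/8$. For small $u$ we may take $D=\{|\xi-N/(2M)|<\delta/M\}$. At $u=0$ we have $\lambda^k=(\xi+iM/2)^2$ modulo $i\gamma$.

## 4. Involution and periodicity

Let $\lambda(b,u)$ be a simple eigenvalue, where $u$ may be complex. Let $\varphi$ and $\varphi^*$ be eigenfunctions of $A$ and of its transpose, normalized by $\langle\varphi\varphi^*\rangle=1$. Locally they are holomorphic in $(b,u)$ with values in $W$. First-order perturbation theory gives
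$$X_\lambda=-\partial_x(\varphi\varphi^*). \tag{7}$$

**Lemma 7.** The fields $X_\lambda$ are tame, locally uniformly in $b$. By (6), each $X_k$ is therefore tame.

*Proof.* Put $p=1+m^2+|n|$ and $w_R=\min((1+|l|)^s,R)$. We have $|P|\gtrsim p$ outside a finite set, and $P\varphi=-u\varphi$. Hence, uniformly in $R$,
$$\|pw_R\hat\varphi\|_{\ell^2}\lesssim\|\varphi\|_0+\|u\|_s\|\varphi\|_{\mathcal A}+\|u\|_0\|w_R\hat\varphi\|_{\ell^1}.$$
Since $1/p\in\ell^2$, we also have $\|w_R\hat\varphi\|_{\ell^1}\le\varepsilon\|pw_R\hat\varphi\|_{\ell^2}+C_\varepsilon\|\varphi\|_0$. Absorb this term and let $R\to\infty$. This gives $\|p(1+|l|)^s\hat\varphi\|_{\ell^2}\lesssim1+\|u\|_s$, and likewise for $\varphi^*$. Now apply the Leibniz rule and $\ell^1*\ell^2\subset\ell^2$ to (7). ∎

Let $u$ be smooth, so that the eigenfunctions are smooth. Take two simple eigenvalues $(b_i,\lambda^{(i)})$, and put
$$\psi_i=e^{b_ix+\lambda^{(i)}y}\varphi_i,\qquad \psi_i^*=e^{-b_ix-\lambda^{(i)}y}\varphi_i^* .$$
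If $b_1-b_2\notin i\mathbb Z$, define
$$\Omega_{12}=e^{(b_1-b_2)x+(\lambda^{(1)}-\lambda^{(2)})y}(\partial_x+b_1-b_2)^{-1}(\varphi_1\varphi_2^*).$$
Then
$$\partial_x\Omega_{12}=\psi_1\psi_2^*,\qquad \partial_y\Omega_{12}=\psi_{1,x}\psi_2^*-\psi_1\psi^*_{2,x}. \tag{8}$$
For the second identity, note that both sides have the same $x$-derivative, and $\partial_x$ is injective on functions with this Floquet multiplier.

**Lemma 8.** Any two simple eigenvalues Poisson commute. In particular, (V3) holds.

*Proof.* Put $F_i=\varphi_i\varphi_i^*$. By (8),
$$d\Omega_{12}\wedge d\Omega_{21}=(F_1\partial_xF_2-F_2\partial_xF_1)\,dx\wedge dy .$$
The form $\Omega_{12}\,d\Omega_{21}$ is periodic, so Stokes' theorem gives $\langle F_1\partial_xF_2\rangle=0$. Continuity removes the restrictions on $u$ and on $b_1-b_2$. ∎

**Proposition 9.** (V4) holds.

*Proof.* We move the parameter of a binary Darboux transformation [MS] once around the gap.

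Let $\mathcal C$ be the circle $|b-N/(2M)-iM/2|=\delta/(2M)$. For $b$ near $\mathcal C$ and small $u\in H^0_{\mathbb C}$, there is a unique eigenvalue $\lambda(b,u)$ near $b^2$, and it is simple. By (6) and periodicity in $b$,
$$\pi I_k=\oint_{\mathcal C}\lambda\,db .$$
Normalize the eigenfunctions by $\langle\varphi_b\rangle=1$. Then $\varphi_b$ and $\varphi_b^*$ are single valued in $b$, and equal $1+O(\|u\|_0)$ in $W$.

Fix $b_0\in\mathcal C$ and a smooth $u$ with $\|u\|_0$ small. Set
$$\tau_b=(b-b_0)(\partial_x+b-b_0)^{-1}(\varphi_b\varphi^*_{b_0}),\qquad u_b=u-2\partial_x^2\log\tau_b .$$
The function $\tau_b$ is holomorphic in $b$, including at $b_0$, where it is independent of $x$. So $u_{b_0}=u$. Moreover,
$$\|\tau_b-1\|_{\mathcal A}+\|\partial_x\tau_b\|_{\mathcal A}+\|\partial_x^2\tau_b\|_0\lesssim\|u\|_0 .$$
Thus $u_b$ is a well-defined closed loop in $H^0_{\mathbb C}$, of size $O(\|u\|_0)$.

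For $b\neq b_0$, let $\Omega$ be the function in (8) built from $\psi=\psi_b$ and $\psi^*=\psi^*_{b_0}$. Then $u_b=u-2\partial_x^2\log\Omega$. By (8),
$$\Omega_y-\Omega_{xx}=-2\psi\psi_x^*,\qquad \Omega_y+\Omega_{xx}=2\psi_x\psi^* .$$
Substitution shows that $\eta=\psi/\Omega$ solves the heat equation with potential $u_b$, and that $\tilde\psi^*=\psi^*/\Omega$ solves its transpose. Next put
$$\tilde\psi=\Omega\,\partial_b\eta=\partial_b\psi-\eta\,\partial_b\Omega .$$
Differentiating (8) in $b$, we obtain
$$(\partial_y-\partial_x^2+u_b)\tilde\psi=\big(u_b-u+2(\eta\psi^*)_x\big)\partial_b\psi=0 .$$

The Floquet exponents of $\eta$ are those of $\psi_{b_0}$, and do not depend on $b$. So $\tilde\psi$ and $\tilde\psi^*$ have exponents $\pm(b,\lambda(b,u))$. Their product is
$$\tilde\psi\tilde\psi^*=\partial_b\partial_x\log\Omega=1+\partial_b\partial_x\log\tau_b,$$
which has mean $1$. Hence $\lambda(b,u_b)=\lambda(b,u)$, and (7) gives
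$$\partial_bu_b=2X_{\lambda(b,\cdot)}(u_b).$$

The fields on the right commute by Lemma 8, and they vanish at $0$. So solving this equation once around $\mathcal C$ gives the time-one map of $2\oint X_\lambda\,db=2\pi X_k$. Since the loop closes, this map fixes $u$. By density it fixes every small $u\in H^0$. ∎

## 5. Uniform estimates

It remains to prove (V2) and the expansion in (V1).

### 5.1 A majorant estimate

Put
$$\rho(m)=1+|m(m-M)|,\qquad g_k(l)=\big(\rho(m)+|n-mN/M|\big)^{-1}.$$
Then $g_k\le1$, $g_k(0)=1$ and $g_k(k-l)=g_k(l)$. Summation in $n$ gives
$$\|g_k(m,\cdot)\|_{\ell^2}\lesssim\rho(m)^{-1/2},\qquad \|g_k^{7/8}(m,\cdot)\|_{\ell^2}\lesssim\rho(m)^{-3/8}. \tag{9}$$
In particular, $\|g_k^{7/8}\|_{\ell^2(\Lambda)}\lesssim1$.

Let $f_1,\dots,f_d\in\ell^2(\Lambda)$ be nonnegative and vanish on $\{m=0\}$. Consider the path sum
$$S_k=\sum_{l_1,\dots,l_{d-1}}\ \prod_{j=1}^df_j(l_j-l_{j-1})\prod_{j=1}^{d-1}g^{(j)}(l_j),\qquad l_0=0,\quad l_d=k .$$
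Let $S_k^0$ be the same sum with $l_d=0$. Each site factor $g^{(j)}$ equals $g_k$, with two permitted exceptions:

* sites with $2\le j\le d-2$ may carry $g_k^{7/8}$;
* at most one *marked* site may carry $(1+|m|/M)g_k$.

**Lemma 10.** $\|S\|_{\ell^2(\Lambda_+)}+\|S^0\|_{\ell^\infty(\Lambda_+)}\le C^d\prod_j\|f_j\|_{\ell^2}$.

*Proof.* The case $d=1$ is trivial, so let $d\ge2$. Put $F_j(m)=\|f_j(m,\cdot)\|_{\ell^2}$. Fix $M,m_1,\dots,m_{d-1}$, and set aside the factor $1+|m|/M$ at the marked site.

**The sums in $n_j$ and $N$.** The sum over the $n_j$ is a product of operators on $\ell^2(\gamma\mathbb Z)$, paired with two end vectors. The operators have kernels
$$g^{(j)}(m_j,n)^{1/2}\,f_j(m_j-m_{j-1},n-n')\,g^{(j-1)}(m_{j-1},n')^{1/2}.$$
By Cauchy–Schwarz, their Hilbert–Schmidt norms are at most
$$F_j(m_j-m_{j-1})\,\|g^{(j)}(m_j,\cdot)\|_{\ell^2}^{1/2}\,\|g^{(j-1)}(m_{j-1},\cdot)\|_{\ell^2}^{1/2}.$$

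The first end vector is $v_N=(g_k^{1/2}f_1)(m_1,\cdot)$, where $m_1\neq0$. For $m\ne0$,
$$\sum_Ng_k(m,n)^2\lesssim\rho^{-2}+\frac M{|m|}\rho^{-1}\lesssim\frac M{|m|}\rho^{-1}.$$
Minkowski's inequality then gives
$$\Big(\sum_N\|v_N\|_{\ell^2}^4\Big)^{1/4}\lesssim F_1(m_1)\,(M/|m_1|)^{1/4}\rho(m_1)^{-1/4}.$$
The last end vector is handled by the symmetry $l\mapsto k-l$.

By Hölder's inequality in $N$ and (9), we obtain
$$\|S_{(M,\cdot)}\|_{\ell^2}\le C^d\sum_{m_1,\dots,m_{d-1}}\ \prod_{j=1}^dF_j(m_j-m_{j-1})\prod_{j=1}^{d-1}p_j(m_j). \tag{10}$$
Here $p_j$ is $\rho^{-1/2}$ or $\rho^{-3/8}$, multiplied by $(M/|m|)^{1/4}$ if $j=1$, by $(M/|M-m|)^{1/4}$ if $j=d-1$, and by $1+|m|/M$ if the site is marked. The values $m_1=0$ and $m_{d-1}=M$ do not occur.

**The sums in $m_j$.** Let $\kappa(m)=(1+|m|)^{-3/4}$ and $m_*=\min(|m|,|M-m|)$. If $m_*=0$, then $p_j\lesssim1$. If $m_*\ge1$, then $\rho\gtrsim m_*\max(m_*,M)$, and the end factors present at an end site have product $O((M/m_*)^{1/4})$. Therefore
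$$p_j(m)\lesssim\kappa(m)+\kappa(M-m).$$
At the marked site we add $1/M$ to the right side, to cover $|m|>2M$.

Expand (10) accordingly into at most $2^d$ terms. Multiplication by $\kappa$ or $\kappa(M-\cdot)$, followed by convolution with $F_j$, has norm $O(\|F_j\|_{\ell^2})$ on $\ell^2(\mathbb Z)$. Write $Q=C^d\prod\|F_j\|_{\ell^2}$. There are three kinds of terms.

* A term containing $1/M$ is at most $Q/M$, by Cauchy–Schwarz at the marked site.
* A term containing only factors $\kappa(m_j)$ equals $V(M)$, where $\|V\|_{\ell^2}\le Q$.
* In any other term, apply Cauchy–Schwarz at the first site carrying $\kappa(M-m_j)$. The part before that site does not depend on $M$, and the part after it is uniformly bounded in $\ell^2$. So the term is at most $\|V\kappa(M-\cdot)\|_{\ell^2}$, with $V$ independent of $M$ and $\|V\|_{\ell^2}\le Q$.

In each case the $\ell^2$ norm in $M$ is $O(Q)$.

For $S^0$, bound the end vectors for each $N$ using $g_k\le1/\rho$. The resulting sums in $m_j$ are $O(Q)$ by the same operator bound. ∎

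### 5.2 Reduction to a $2\times2$ block

Fix $u_0\in H^0$ and put $R=1+\|u_0\|_0$. Let $\varepsilon>0$ be small, depending only on $R$ and $Y$. Choose a finite symmetric set $\mathcal F\subset\{m\ne0\}$ such that $u_0$ belongs to
$$U=\{u\in H^0_{\mathbb C}:\ \|u\|_0<R,\ \|\hat u\,1_{\mathcal F^c}\|_{\ell^2}<\varepsilon\}.$$
This set is open and convex, and it contains $0$.

For all but finitely many $k$,
$$\min(g_k(l),g_k(l+h))\le\varepsilon^8\qquad(l\in\Lambda,\ h=(m',n')\in\mathcal F). \tag{11}$$
Indeed, if $M>|m'|$, then one of $m,m+m'$ is outside $\{0,M\}$, and there $\rho\ge M$. If $M$ is bounded, then $|n'-m'N/M|\to\infty$ as $|N|\to\infty$.

Call $k$ **high** if (11) holds. When $u_0=0$ we take $\mathcal F=\emptyset$, and then every $k$ is high.

For $u\in U$, put $f(h)=|\hat u(h)|+|\hat u(-h)|$ and $\tilde f=f1_{\mathcal F^c}+\varepsilon f$. For high $k$,
$$g_k(l)f(h)g_k(l+h)\le g_k(l)^{7/8}\tilde f(h)\,g_k(l+h)^{7/8},\qquad \|\tilde f\|_{\ell^2}\le4\varepsilon R. \tag{12}$$

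Replace the parameters $(b,\lambda)$ by $a_0=P(0)$ and $a_1=P(k)$. Then
$$\lambda=a_0+b^2,\qquad b=\frac N{2M}-\frac{iM}2+\frac{a_0-a_1}{2iM}, \tag{13}$$
and
$$P(l)=m(m-M)+i\Big(n-\frac{mN}M\Big)+a_0\frac{M-m}M+a_1\frac mM .$$
Let $|a_0|,|a_1|\le\delta$ and $l\ne0,k$. The last two terms together are at most a quarter of the modulus of the sum of the first two. So $|P(l)|^{-1}\lesssim g_k(l)$.

Let $\Pi$ be the projection onto the span of $e_0,e_k$. Let $G$ be the multiplier equal to $1/P$ off $\{0,k\}$ and to $0$ on $\{0,k\}$. By (12),
$$\|G\|_{L^2\to\mathcal A}\lesssim1,\qquad \|GuG\|_{L^2\to\mathcal A}+\|Gu\Pi\|_{L^2\to\mathcal A}\lesssim\varepsilon R .$$
For small $\varepsilon$, the operator $(Gu)^2$ has norm at most $\frac12$ on $\mathcal A$, so $\|(1+Gu)^{-1}\|\lesssim R$. Hence $P+u$ has a kernel exactly when $\operatorname{diag}(a_0,a_1)+B$ does, where
$$B=\begin{pmatrix}\alpha_0&\beta_-\\ \beta_+&\alpha_1\end{pmatrix}=\Pi u(1+Gu)^{-1}\Pi=\sum_{d\ge1}\Pi u(-Gu)^{d-1}\Pi .$$
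Condition (11) forces $\pm k\notin\mathcal F$. So all entries of $B$ are $O(\varepsilon R^3)$, and we may assume they are at most $\delta/4$.

**Lemma 11.** For high $k$ and real $u\in U$,
$$MI_k(u)=-\frac1{(2\pi i)^2}\oint_{|a_0|=\delta}\oint_{|a_1|=\delta}\log\Big(1-\frac{\beta_+\beta_-}{(a_0+\alpha_0)(a_1+\alpha_1)}\Big)\,da_1\,da_0 . \tag{14}$$

*Proof.* The right side $J_k$ is holomorphic on $U$. By Lemma 6 and convexity of $U$, it suffices to treat small real $u$.

For $|a_0|=\delta$, Rouché's theorem shows that $\mathcal D=a_1+\alpha_1-\beta_+\beta_-/(a_0+\alpha_0)$ has exactly one zero $a_1^*(a_0)$ in $|a_1|<\delta$. The logarithm in (14) equals
$$\log(\mathcal D/a_1)-\log(1+\alpha_1/a_1).$$
The second term is holomorphic in $a_0$, so it integrates to zero. The first differs from $\log(1-a_1^*/a_1)$ by a function holomorphic in $a_1$. Therefore
$$J_k=\frac1{2\pi i}\oint a_1^*\,da_0 .$$

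The points $(a_0,a_1^*(a_0))$ form a loop of eigenvalues. By (13), along this loop
$$\oint\lambda\,db=\frac1{2iM}\oint a_1^*\,da_0=\frac\pi MJ_k .$$
At $u=0$ we have $a_1^*=0$. The loop is then the circle $|\xi-N/(2M)|=\delta/(2M)$, positively oriented, on the branch $\lambda^k$. So for small $u$ the integral equals $\pi I_k$ by (6). ∎

Taking $u_0=0$ in (14) gives $MI_k=|\hat u(k)|^2+O(\|u\|_0^3)$ for every $k$. With Lemma 6, this proves (V1).

### 5.3 Proof of (V2)

Lemmas 6 and 7 handle the finitely many $k$ that are not high. For high $k$, formula (14) extends $I_k$ holomorphically to $U$.

The degree-$d$ terms of $\beta_\pm$ are bounded by $C^dS_k$, and those of $\alpha_0,\alpha_1$ by $C^dS_k^0$, with all $f_j=f$. For paths starting at $k$, use the symmetry $l\mapsto k-l$.

We need such path sums with at most one marked site and at most two *special* steps, in which $f$ is replaced by another function. There are at least $d/2-5$ disjoint pairs of adjacent unmarked sites in $\{2,\dots,d-2\}$ that are joined by an ordinary step. Apply (12) to each pair, and then apply Lemma 10. The resulting bound is
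$$(CR)^d\,\varepsilon^{\max(d/2-5,\,0)}\times(\text{product of the }\ell^2\text{ norms of the special factors}). \tag{15}$$
Choose $\varepsilon$ with $CR\sqrt\varepsilon\le\frac12$. Then (15) is summable in $d$ against any power of $d$. In particular, $U$ does not depend on $s$.

Put $w(l)=(1+|l|)^s$ and $h_j=l_j-l_{j-1}$. Let $B_k=\sup_{a_0,a_1}(|\beta_+|+|\beta_-|)$. Since $w(k)\le d^s\sum_jw(h_j)$, estimate (15) gives
$$\|w(k)B_k\|_{\ell^2}\lesssim\|u\|_s. \tag{16}$$
By (14), $M|I_k|\lesssim B_k^2$. Hence $\sum M|I_k|$ is bounded on $U$.

Now let $v\in H^0_{\mathbb C}$ be a trigonometric polynomial. We have $\langle vX_k\rangle=-dI_k(\partial_xv)$. Differentiating (14) gives
$$|\langle vX_k\rangle|\lesssim B_kc_k+B_k^2c_k^0,$$
where
$$c_k=M^{-1}\sup|d\beta_\pm(\partial_xv)|,\qquad c_k^0=M^{-1}\sup|d\alpha_{0,1}(\partial_xv)| .$$

In the path sums for these derivatives, one step carries
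$$\frac{|m_j-m_{j-1}|}M\,w(h_j)\,f_v(h_j),\qquad f_v(h)=\frac{|\hat v(h)|+|\hat v(-h)|}{w(h)} .$$
Here $\|f_v\|_{\ell^2}\le2\|v\|_{-s}$. The first factor is at most $|m_j|/M+|m_{j-1}|/M$. Each summand either marks one site or, at an endpoint of the path, is at most $1$. For the second factor, use
$$w(h_j)\le d^s\Big(w(k)+\sum_{i\ne j}w(h_i)\Big).$$
By (15), it follows that $c_k\le w(k)c_k'+c_k''$, where
$$\|c'\|_{\ell^2}\lesssim\|v\|_{-s},\qquad \|c''\|_{\ell^2}\lesssim\|u\|_s\|v\|_{-s}.$$
The same holds for $c_k^0$, with $\ell^\infty$ in place of $\ell^2$. Together with (16), this yields
$$\sum_{k\text{ high}}|\langle vX_k(u)\rangle|\le C_s\|u\|_s\|v\|_{-s}\qquad(u\in U\cap H^s_{\mathbb C}).$$
Duality gives (V2). ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.** We have verified (V1)–(V4), so Theorem 3 gives (a) and (b).

For (c), let $u$ be smooth and use the Lax pair
$$L=\partial_y-\partial_x^2+u,\qquad \mathcal B=-4\partial_x^3+6u\partial_x+3u_x+3\partial_x^{-1}u_y .$$
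The commutator $[\mathcal B,L]$ is multiplication by $X_{\mathcal H}(u)$, the right side of (1). For a simple eigenvalue, integration by parts gives
$$d\lambda(X_{\mathcal H})=-\langle\psi^*[\mathcal B,L]\psi\rangle=0 .$$
By (6), $d\mathcal H(X_k)=0$. So $\mathcal H$ is invariant under the rotation of each $z_k$. By density and continuity, it is invariant under $\mathbb G$ on $H^1$. ∎

**Proof of Theorem 2.** (a) By Theorem 1, a smooth solution satisfies $\dot z_k=i\nu_kz_k$, where $\nu_k=\partial\mathcal H/\partial I_k$ if $z_k\ne0$. Hence on smooth data the flow preserves the actions and commutes with $\mathbb G$. By continuity of Bourgain's flow, the same holds on $H^0$.

If $z_k(u_0)\ne0$, the ratio $z_k(u(t))/z_k(u_0)$ therefore has modulus one and depends only on $t$ and the actions. By the group law it is a continuous character of $\mathbb R$, so it equals $e^{i\nu_kt}$.

Consequently $\Phi(u(t))$ is a uniform limit in $H^s$ of trigonometric polynomials in $t$. It stays on the compact torus $\mathbb G\Phi(u_0)$, where $\mathbb G$ acts by rotating Fourier coefficients. Since $\Phi^{-1}$ is uniformly continuous on that torus, $u$ is almost periodic.

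(b) The set $K=\{\|u\|_\sigma\le R\}$ is compact in $H^0$, and so is $\mathbb G\Phi(K)$. The tame bounds for $\Phi$ and $\Phi^{-1}$ are uniform on these sets. The claim follows because $\|\Phi(u(t))\|_s$ is constant.

(c) The set $\Phi(\mathcal T)=\mathbb G\Phi(u_*)$ is compact in $H^s$. By (a), the distance from $\Phi(u(t))$ to it is constant. The maps $\Phi$ and $\Phi^{-1}$ are Lipschitz near the compact sets $\mathcal T$ and $\Phi(\mathcal T)$.

(d) Since $\Phi$ commutes with translations in $y$, we have $I_{(M,N)}(u_*)=0$ for $N\ne0$.

For a potential independent of $y$, the numbers $-\lambda_j$ are the eigenvalues of $-(\partial_x+b)^2+u$. These are invariant under $b\mapsto-b$, so $\Delta_M^2$ is even in $\xi$. Deforming $u_*$ to $0$ shows that $\Gamma_{(M,0)}$ is symmetric about $0$.

If $I_{(M,0)}(u_*)\ne0$, it follows that $\Delta_M(0,u_*)^2>1$. This says that the $M$-th spectral gap of the Hill operator $-\partial_x^2+u_*$ is open.

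A cnoidal wave is a Lamé potential $2\wp+\text{const}$, and by Ince's theorem its Hill operator has exactly one open gap [MW]. So exactly one action of $u_*$ is nonzero. The $\mathbb G$-orbit of $\Phi(u_*)$ is then the set of its $x$-translates. By equivariance, $\mathcal T$ is the set of $x$-translates of $u_*$. ∎

## References

[A] S. Angenent, The zero set of a solution of a parabolic equation, *J. Reine Angew. Math.* 390 (1988).

[B] J. Bourgain, On the Cauchy problem for the Kadomtsev–Petviashvili equation, *Geom. Funct. Anal.* 3 (1993).

[BM] D. Bambusi, A. Maspero, Birkhoff coordinates for the Toda lattice in the limit of infinitely many particles with an application to FPU, *J. Funct. Anal.* 270 (2016).

[E] L. H. Eliasson, Normal forms for Hamiltonian systems with Poisson commuting integrals: elliptic case, *Comment. Math. Helv.* 65 (1990).

[FKT] J. Feldman, H. Knörrer, E. Trubowitz, *Riemann Surfaces of Infinite Genus*, AMS, 2003.

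[FM] H. Flaschka, D. W. McLaughlin, Canonically conjugate variables for the Korteweg–de Vries equation and the Toda lattice with periodic boundary conditions, *Progr. Theoret. Phys.* 55 (1976).

[GeK] P. Gérard, T. Kappeler, On the integrability of the Benjamin–Ono equation on the torus, *Comm. Pure Appl. Math.* 74 (2021).

[GP] M. Gallone, S. Pasquali, Metastability phenomena in two-dimensional rectangular lattices with nearest-neighbour interaction, arXiv:1911.12648.

[GrK] B. Grébert, T. Kappeler, *The Defocusing NLS Equation and Its Normal Form*, EMS, 2014.

[HLP] M. Haragus, J. Li, D. E. Pelinovsky, Counting unstable eigenvalues in Hamiltonian spectral problems via commuting operators, arXiv:1609.05125.

[HST] S. Herr, R. Schippa, N. Tzvetkov, The Cauchy problem for the periodic Kadomtsev–Petviashvili-II equation below $L^2$, arXiv:2407.12222.

[KaP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

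[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, *Ann. of Math.* 163 (2006).

[Kr] I. M. Krichever, Spectral theory of two-dimensional periodic operators and its applications, *Russian Math. Surveys* 44:2 (1989).

[KuP] S. Kuksin, G. Perelman, Vey theorem in infinite dimensions and its application to KdV, *Discrete Contin. Dyn. Syst.* 27 (2010).

[LYY] H. Liu, Z. You, X. Yuan, A parameterization of small-amplitude KP finite-gap solutions via classical Schottky uniformization and persistence of one- and two-gap solutions, arXiv:2608.20721.

[MS] V. B. Matveev, M. A. Salle, *Darboux Transformations and Solitons*, Springer, 1991.

[MW] W. Magnus, S. Winkler, *Hill's Equation*, Interscience, 1966.

[T] N. Tzvetkov, Long time bounds for the periodic KP-II equation, *Int. Math. Res. Not.* (2004).

[V] E. Vesentini, On the subharmonicity of the spectral radius, *Boll. Un. Mat. Ital.* (1968).

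[Z] N. T. Zung, Torus actions and integrable systems, arXiv:math/0407455.
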